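# Counting flux vacua on the whole moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the integral self-dual classes of self-intersection at most $L$ in a variation of Hodge structure of rank $b$ over a quasi-projective base. When there are as many equations as moduli, as for flux vacua, the count is $L^{b/2}P(\log L)+O(L^{b/2-\delta})$ for a polynomial $P$. In weight two, $P$ is the expected multiple of a Chern number, which gives an asymptotic formula for degrees of Noether–Lefschetz loci. In contrast, the Ashok–Douglas prediction fails for every Calabi–Yau threefold with a large complex structure point. For the mirror quintic the true index of vacua is asymptotically $37/12$ times the predicted one. For the mirror of $\mathbb P(1,1,1,6,9)[18]$ even the predicted order of growth is wrong.

## 1. Introduction

Let $S$ be a smooth connected quasi-projective variety of dimension $m$. Let $(V,Q)$ be a polarized integral variation of Hodge structure on $S$, of rank $b$ and weight $2d$. Write $C$ for the Weil operator, $h=Q(C\cdot,\cdot)$ for the Hodge metric, and $V_{\mathbb R}=V^+\oplus V^-$ for the eigenbundles of $C$. Put
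$$E=\bigoplus_{p>d,\ p-d\text{ odd}}V^{p,2d-p},$$
and orient $V^-$ by the projection $V^-\cong\bar E$.

A *vacuum* is a pair $(s,v)$ with $0\ne v\in V_{\mathbb Z,s}$ and $C_sv=v$. Let $Z(L)$ be the space of vacua with $Q(v,v)\le L$. A vacuum is a zero of the section $v^-$ of $V^-$, where $v$ is extended flatly. It is *regular* if this zero is transverse.

Call $V$ *balanced* if $\operatorname{rk}E=m$. This holds for flux compactifications of type IIB string theory and of F-theory. Regular vacua are then isolated and have a sign. Let $\mathcal N^\pm(L)$ count those of each sign in $Z(L)$. The *number* of vacua is $\mathcal N=\mathcal N^++\mathcal N^-$, and their *index* is $\mathcal N^+-\mathcal N^-$.

Treating $v$ as a continuous variable, as in Ashok–Douglas [AD] and Denef–Douglas [DD], gives the prediction $\mathcal N^\pm(L)\sim c^\pm L^{b/2}$, where
$$c^\pm=|\operatorname{disc}Q|^{-1/2}\int_S\int_{v\in V_s^+,\ Q(v,v)\le1}\Theta_s(v)_\pm\,dv .$$
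Here $\Theta_s(v)$ is the pullback of the volume form of $V_s^-$ by the derivative of $v^-$, and the subscripts denote positive and negative parts. One has
$$c^+-c^-=\frac{\pi^{b/2}}{\Gamma(b/2+1)\,|\operatorname{disc}Q|^{1/2}}\int_Sc_m(E).\tag{1}$$

### Previous results

- Douglas–Shiffman–Zelditch [DSZ] proved the prediction for type IIB vacua over compact subsets of $S$.
- Lu–Douglas [LD] proved that the integrals converge on all of $S$ and that $\int_Sc_m(E)$ is a rational Chern number. Their motivation was to control the total number of vacua.
- Bakker–Grimm–Schnell–Tsimerman [BGST] proved that $Z(L)$ has finitely many components, extending the theorem of Cattani–Deligne–Kaplan [CDK] on Hodge classes. Their theorem gives no bound in $L$. Grimm–Monnee [GM] conjectured that the complexity of $Z(L)$ is polynomial in $L$.
- For Hodge classes, Tayou–Tholozan [TT] proved equidistribution. Tayou [Ta] and García [Ga] treated variations of K3 type over noncompact curves. For general $V$, Urbanik [Ur] bounded the degree of the Hodge locus by a power of $L$ with exponent quadratic in $b$.

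### New results

**Theorem 1.**

(a) For any $V$, the space $Z(L)$ has $O(L^{b/2}\log^mL)$ connected components. Only $O(L^{(b-1)/2}\log^mL)$ of them contain a nonregular vacuum.

(b) If $V$ is balanced, there are $\delta>0$ and real polynomials $P^\pm$ of degree at most $m$ with
$$\mathcal N^\pm(L)=L^{b/2}P^\pm(\log L)+O(L^{b/2-\delta}).$$
They satisfy $\lim_{x\to\infty}P^\pm(x)\ge c^\pm$.

(c) If moreover $N^3=0$ for all $N$ in the local monodromy cones, then $P^\pm=c^\pm$.

Put $P=P^++P^-$ and $c=c^++c^-$. By (a), the number of components of $Z(L)$ has the same expansion as $\mathcal N(L)$.

The type IIB setting is as follows. Let $H$ be a polarized integral variation of weight 3 with Hodge numbers $(1,n,n,1)$, over a smooth quasi-projective $M$ of dimension $n\ge1$. Let $Y$ be a modular curve of full level at least 3, of degree $\mu$ over the $j$-line, with its weight one variation $H^1$. Take $S=M\times Y$ and $V=H\boxtimes H^1$. This is balanced, with $b=4n+4$.

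A *large complex structure point* of $M$ is a normal crossing of $n$ boundary divisors, with unipotent monodromies $e^{N_j}$, such that:

- the weight filtration $W$ of $\sum N_j$ has graded pieces $\mathrm{gr}_3,\mathrm{gr}_1,\mathrm{gr}_{-1},\mathrm{gr}_{-3}$ of ranks $1,n,n,1$;
- the lines $N_j\,\mathrm{gr}_3$ span $\mathrm{gr}_1$.

**Theorem 2.**

(a) If $M$ has a large complex structure point, then $\lim_{x\to\infty}P(x)>c$.

(b) Suppose that $n=2$ and that, at such a point, $N_1$ has rank 3 and $N_1^3\neq0$. Then $\mathcal N(L)\gg L^6\log L$, so the proportion of vacua over any compact subset of $S$ tends to zero. This applies to the mirror of the degree 18 hypersurface in $\mathbb P(1,1,1,6,9)$.

(c) Suppose that $n=1$ and that $H$ is unimodular with unipotent local monodromy. At each large complex structure point $p$, let $\kappa_p$ be the order of the cokernel of $N:\mathrm{gr}_1H_{\mathbb Z}\to\mathrm{gr}_{-1}H_{\mathbb Z}$. Then
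$$P^+=c^+,\qquad P^-=c^-+\frac{\pi^4}{24}\cdot\frac{\mu}{144}\sum_p\kappa_p .$$
Hence the index is
$$\frac{(\pi L)^4}{24}\cdot\frac{\mu}{12}\Big(\deg H^{3,0}-\deg H^{2,1}-\frac1{12}\sum_p\kappa_p\Big)+O(L^{4-\delta}),$$
where the degrees are those of the canonical extensions. For the mirror quintic the leading coefficient is $37/12$ times (1).

Thus the Gauss–Bonnet–Chern integral of [LD] accounts for only part of the leading term. These are statements about $L\to\infty$ in a fixed family, whereas in a given string compactification $L$ is fixed.

Finally, fix an embedding $S\subset\mathbb P^N$. By [CDK], the pairs $(s,v)$ with $v$ an integral Hodge class and $0<Q(v,v)\le L$ form a variety $\mathrm{Hdg}(L)$ finite over $S$. Let $\deg\mathrm{Hdg}(L)$ be the sum of the degrees of its irreducible components.

**Corollary 3.** For any $V$, $\deg\mathrm{Hdg}(L)=O(L^{b/2}\log^mL)$. If $V$ has weight two with Hodge numbers $(r,b-2r,r)$ and $1\le r\le m$, then
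$$\deg\mathrm{Hdg}(L)=\frac{(\pi L)^{b/2}}{\Gamma(b/2+1)\,|\operatorname{disc}Q|^{1/2}}\int_{S'}c_r(V^{2,0})+O(L^{b/2-\delta}),$$
where $S'$ is a very general linear section of dimension $r$.

**Method.** Near infinity, some coordinates of $v$ are forced to vanish and others take only a few values. We sum over these coordinates exactly and replace only the remaining sums by integrals. The resulting density extends continuously to a space with corners that compactifies the moduli and $L$ together. Its boundary values determine $P$. The extra terms resemble the contribution of reducible forms to Shintani's count of binary cubic forms [Sh].

"Definable" means definable in the o-minimal structure $\mathbb R_{\mathrm{an,exp}}$ [DM], whose use in Hodge theory comes from [BKT].

## 2. The Hodge metric at infinity

In this section the weight is arbitrary. Take a small polydisc in a normal crossing compactification, with coordinates $(q_1,\dots,q_n,w)$, boundary $q_1\cdots q_n=0$ and unipotent monodromies $e^{N_j}$. We allow $n=0$. Write $q_j=e^{2\pi iz_j}$, $z_j=x_j+iy_j$ and $N_x=\sum x_jN_j$. After rescaling the $q_j$, a smaller closed polydisc, minus the boundary divisor, is covered by the sector
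$$\Sigma=\{y_1\ge\dots\ge y_n\ge1,\ 0\le x_j<1,\ w\in B\}$$
and its permutations. Put $y_{n+1}=1$ and $\tau_k=(y_{k+1}/y_k)^{1/2}$. Then $(\tau,x,w)$ ranges in the compact set $\mathcal B=[0,1]^n\times[0,1]^n\times B$.

We use four standard facts.

**(F1)** ([Sc], [CK, §2].) The period map is $\Phi=e^{N_z}e^{\Gamma(q,w)}F$, with $\Gamma$ holomorphic, $\Gamma(0,0)=0$ and $[N_j,\Gamma|_{q_j=0}]=0$. In particular, $\Phi$ is definable on $\Sigma$.

**(F2)** ([CKS], [Ka]; see [BKT, §4].) All positive combinations of $N_1,\dots,N_k$ have the same weight filtration $W^k$, centred at 0. Each $N_j$ preserves $W^k$, and lowers it by 2 if $j\le k$. On $\mathrm{gr}^{W^k}_i$, the filtration $W^{k+1}$ induces the weight filtration of $N_{k+1}$ centred at $i$. The $W^k$ have a common rational splitting
$$V_{\mathbb Q}=\bigoplus_{l\in\mathbb Z^n}V_l,\qquad W^k_i=\bigoplus_{l_k\le i}V_l .$$
Over $\mathbb C$ they have a common splitting with $F$.

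**(F3)** ([CKS, 5.21], [Ka].) For fixed $v\in V_l$ we have $h(v,v)\ll a_l^2$ on $\Sigma$, where $a_l=\prod_k\tau_k^{-l_k}$.

**(F4)** ([Sc, 5.13], [CKS, §3].) A one-variable nilpotent orbit satisfies $e^{iyN}F'=g(y)y^{-\Xi/2}F_\sharp$ for large $y$. Here $\Xi$ is a real grading of $W=W(N)$, orthogonal for the Hodge metric of $F_\sharp$. The $g(y)$ are real isometries, with a convergent expansion $g(y)^{-1}=1+\sum_{j\geq1} f_jy^{-j}$ in which $f_jW_i\subset W_{i+j}$.

We may assume $Q(V_l,V_{l'})=0$ unless $l+l'=0$. Indeed, if $Q_0$ is this part of $Q$, then $Q=Q_0(u\cdot,\cdot)$ with $u$ rational, unipotent, filtered and $Q_0$-self-adjoint. Replace $V_l$ by $u^{-1/2}V_l$.

Let $e$ be the isometry acting by $a_l$ on $V_l$. Call $l$ a *weight* if $V_l\ne0$. Fix a total order $\prec$ on the weights, given by the sizes of the $a_l$ at a generic point of $\Sigma$.

**Proposition 4.** There are smooth functions $\nu^\circ$ and $c_l$ on the compact set $\mathcal B$ with these properties.

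1. $\nu^\circ$ is an isometry of $(V_{\mathbb R},Q)$, and $(\nu^\circ-1)V_l\subset\bigoplus_{l'\prec l}V_{l'}$.
2. $c_l$ maps $V_l$ to $V_{-l}$, and $Q(c_l\cdot,\cdot)$ is positive definite on $V_l$.
3. With $\nu=\nu^\circ e^{-N_x}$, we have $\nu C\nu^{-1}=a_l^2c_l$ on $V_l$.
4. On the face $\tau_k=0$, the map $\nu^\circ$ preserves $W^k$, and $\nu^\circ$ and $c_l$ do not depend on $x_1,\dots,x_k$.

The boundedness of $\nu$ is essentially the Siegel set theorem of [BKT]. We need smoothness up to the boundary.

*Proof. Step 1: the rescaled period map is smooth on $\mathcal B$.* Write $\Gamma=\Gamma(0,w)+\sum_jq_j\Gamma_j(q_j,\dots,q_n,w)$ and consider
$$\tilde\Phi=e\cdot e^{-N_x}\Phi=\exp\big(i\operatorname{Ad}(e)N_y\big)\exp\big(\operatorname{Ad}(e)\Gamma\big)\,eF.\tag{2}$$
By (F2), $\operatorname{Ad}(e)(y_jN_j)$ is polynomial in $\tau$. So is $\operatorname{Ad}(e)\Gamma(0,w)$, because $\Gamma(0,w)$ commutes with all the $N_j$.

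By (F1), $\Gamma_j$ commutes with $N_1,\dots,N_{j-1}$. So $\operatorname{Ad}(e)\Gamma_j$ has poles only in $\tau_j,\dots,\tau_n$. These are absorbed by the factor $q_j=e^{2\pi ix_j}\exp(-2\pi(\tau_j\cdots\tau_n)^{-2})$.

By (F2) there is a complex automorphism $g$, preserving all the $W^k$, such that $g^{-1}F$ is graded by the $V_l$. Then $eF=(ege^{-1})g^{-1}F$, and $ege^{-1}$ is polynomial in $\tau$ with constant determinant. Thus $\tilde\Phi$ extends smoothly to $\mathcal B$, with values in the compact dual.

Let $K$ be the Hodge metric of $\tilde\Phi$. It is bounded by (F3) and has constant determinant. So $\tilde\Phi$ stays in a compact subset of the period domain, and $K$ is smooth and positive definite on $\mathcal B$.

*Step 2: the block $K_{ll'}$ is $\prod_k\tau_k^{|l_k-l'_k|}$ times a smooth function.* By Taylor's theorem, it suffices to show $K_{ll'}=O(\tau_k^{|l_k-l'_k|})$ as $\tau_k\to0$, with the other variables fixed in the interior. Setting $q_1=\dots=q_k=0$ in $\Gamma$ changes $K$ by a term vanishing to infinite order. What remains is a one-variable nilpotent orbit with parameter $y=\tau_k^{-2}$ and weight filtration $W^k$.

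In (F4), if $u\in W_j$, then the component of $g(y)^{-1}u$ of $\Xi$-weight $i$ is $O(y^{-\max(i-j,0)})$. So the Hodge product of $u$ with any fixed vector is $O(y^j)$. The product of vectors in $V_l$ and $V_{l'}$ is therefore $O(y^{\min(l_k,l'_k)})$. Dividing by $a_la_{l'}$ gives the claim.

*Step 3: Gram–Schmidt.* Write $K=\tilde\nu^{\,t}D\tilde\nu$, with $D$ block diagonal and $\tilde\nu$ block unipotent for $\prec$. By the triangle inequality, the divisibility in Step 2 is preserved by Schur complements, so it holds for $\tilde\nu$. Put $\nu^\circ=e^{-1}\tilde\nu e$. Its block $V_{l'}\to V_l$ is $\prod_k\tau_k^{2\max(l_k-l'_k,0)}$ times a smooth function. So $\nu^\circ$ is smooth and preserves $W^k$ when $\tau_k=0$. By (2), $K$ is independent of $x_1,\dots,x_k$ on that face.

The spaces $\nu^{-1}V_l$ give the $h$-orthogonal splitting of the filtration $V_{\preceq l}$. This filtration is self-dual for $Q$, so $\nu^{-1}V_l=V_{\preceq l}\cap CV_{\preceq-l}$. Hence $C$ exchanges $\nu^{-1}V_l$ and $\nu^{-1}V_{-l}$, and $\nu$ is an isometry. Finally,
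$$h(v,v)=\sum_la_l^2D_l\big((\nu v)_l,(\nu v)_l\big).$$
Define $c_l$ by $Q(c_l\cdot,\cdot)=D_l$. ∎

## 3. Counting lattice points

Return to even weight. To prove Theorem 1 we may pass to a finite étale cover with unipotent local monodromy. Cover a compactification by finitely many polydiscs as in §2, and choose a definable Lipschitz partition of unity. We work in one sector, with cutoff function $\chi$ and flat lattice $\Lambda$.

### 3.1. Frozen coordinates

Let $0\ne v\in\Lambda$, and let $l$ be the largest weight with $v_l\ne0$. Then $(\nu v)_l=v_l$ is bounded away from zero, so $h(v,v)\gg a_l^2$. Hence there is a constant $\vartheta$ such that, with $R=\vartheta\sqrt L$,
$$h(v,v)\le L\ \text{ and }\ a_l\ge R\quad\Longrightarrow\quad v_l=0 .$$

Put $\eta_j=\log y_j$ and $\lambda=\log R$. Cut the cone $\{\eta_1\ge\dots\ge\eta_n\ge0,\ \lambda\ge0\}$ along the hyperplanes $a_l=a_{l'}$ and $a_l=R$. Subdivide it into rational simplicial cones. Common boundaries of cones or sectors are assigned to just one of them.

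Fix a cone $\sigma$, with generators $\gamma_0,\dots,\gamma_n$ on which $\lambda$ and all $\log\tau_k$ are integers. Define $\rho\in(0,1]^{n+1}$ by
$$(\eta,\lambda)=\sum_i(-\log\rho_i)\gamma_i .$$
Every Laurent monomial in $\tau$ and $R$ that is at most 1 on $\sigma$ is a monomial in $\rho$ with nonnegative exponents.

Use the order $\prec$ given by the interior of $\sigma$. Call a weight $l\succ0$ *frozen* if $a_l\ge R$ on $\sigma$, and *free* otherwise. Let $\hat a_l$ be the point of $[R^{-1},R]$ nearest to $a_l$, and let $\hat e$ be the isometry acting by $\hat a_l$ on $V_l$. Put
$$A=\bigoplus_{l\text{ free}}V_{l,\mathbb R},\qquad U=\bigoplus_{l\preceq0}V_{l,\mathbb R},\qquad X=R^{-1}\hat ev,\qquad X'=R^{-1}\hat e\nu v .$$
Since $\nu$ is triangular, $\hat e\nu\hat e^{-1}$ and its inverse are smooth in $(\rho,x,w)$, for $\rho$ in the *closed* cube $[0,1]^{n+1}$.

Every vacuum to be counted has $v\in A\oplus U$. By Proposition 4, such a $v$ is self-dual exactly when
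$$\mathcal E(s,v):=\Big((X'_{-l}-c_lX'_l)_{l\succ0},\ (X_0')^-\Big)=0 .$$
Here $\pm$ refers to the eigenspaces of $c_0$, which we trivialize over $\mathcal B$ by smooth frames of joint determinant $\pm1$. For frozen $l$, the equation reads $X'_{-l}=0$. The vector $\mathcal E$ is $v^-$ written in a smooth frame of $V^-$.

On solutions, $Q(v,v)/R^2\asymp|X'|^2\asymp|X|^2$. Therefore $Q(v,v)\le L$ implies
$$|v_l|\ll R/\hat a_l\quad\text{for all }l.\tag{3}$$
All sides of this box are at least 1, and their product is $R^b$.

Group the points of $\Sigma$ into *dyadic classes* according to the integer parts of the $\log\hat a_l$. The map $\eta\mapsto(\log\hat a_l)_l$ has boundedly many affine pieces, and takes values in a cube of side $2\log R$. So there are $O(\log^nR)$ classes.

By (3), only $O(R^b\log^nR)$ lattice vectors occur. For each $v$, the set $\{s\in\Sigma:C_sv=v\}$ belongs to one definable family, so it has boundedly many components. This proves the first assertion of Theorem 1(a).

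### 3.2. Integrating over $U$

We use a form of Davenport's lemma; compare [BW].

**Lemma 5.** Let $\psi$ range over a uniformly bounded definable family of functions on $\mathbb R^k$, and fix a lattice $\Lambda'\subset\mathbb Q^k$. If $\psi$ is supported in a box with sides $B_i\ge1$, then for every $u_0$,
$$\sum_{u\in u_0+\Lambda'}\psi(u)=\frac{1}{\operatorname{covol}\Lambda'}\int\psi+O\Big(\frac{B_1\cdots B_k}{\min B_i}\Big).$$

*Proof.* Split $\Lambda'$ into cosets of a multiple of $\mathbb Z^k$. By the monotonicity theorem, $\psi$ has uniformly bounded variation on lines parallel to the axes. Replace the sums by integrals one variable at a time. ∎

Let $\Lambda_U=\Lambda\cap U$, and let $\Lambda_A$ be the projection to $A$ of $\Lambda\cap(A\oplus U)$. Put $\varepsilon=R^{-1}\hat e|_A$. Its eigenvalues $a_l/R$ are monomials in $\rho$.

Fix $t\in A$. For each $s$, the map sending $u\in U$ to $(\mathcal E,(X'_0)^+)$, evaluated at $v=t+u$, is an affine isomorphism. Its determinant has absolute value $(R^b\det\varepsilon)^{-1}$. Let $\varphi_t(s,\omega)\in U$ be the preimage of $(0,\omega)$. Then $t+\varphi_t$ parametrizes the self-dual vectors in $t+U$. The map $\varphi_t$ is a submersion exactly at the regular ones.

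By Sard's theorem, the $u$ for which $t+u$ is a nonregular solution somewhere form a null set. For each dyadic class and each $t\in\Lambda_A$, apply Lemma 5 to the indicator function of this set, restricted to $Q\le L$. The sides of (3) in $U$ are at least $R$. So only $O(R^{b-1}\log^nR)$ lattice vectors give nonregular vacua. This completes the proof of Theorem 1(a).

Now let $V$ be balanced. At a solution, let $J$ be the determinant of the derivative of $\mathcal E$ with respect to $(\eta,x,w)$, at fixed $v$ and $R$. Order the rows so that $J$ has the sign of the vacuum. Implicit differentiation gives
$$|\det d\varphi_t|=R^b\det\varepsilon\cdot|J| .$$
The entries of this determinant are computed from
$$dX'=\big(d\hat e\,\hat e^{-1}+\hat e\,d\nu\,\nu^{-1}\hat e^{-1}\big)X'.\tag{4}$$
It follows that $J$ is a polynomial in $T=\varepsilon t$ and $\omega$, with coefficients smooth in $(\rho,x,w)$ on the closed cube.

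Let $\mathcal M^\pm(L)$ count the regular vacua of sign $\pm$ with weight $(1-Q(v,v)/L)_+$. For each $t$ and each dyadic class, let $\psi(u)$ be the sum of $\chi(s)(1-Q(v,v)/L)_+$ over the regular solutions $s$ of that sign for $v=t+u$, with $(\eta,\lambda)\in\sigma$. This is a bounded definable family.

Apply Lemma 5 and the change of variables $\varphi_t$, then sum over $t$ and the classes. The contribution of $\sigma$ to $\mathcal M^\pm(L)$ is
$$R^b\int_{\sigma_\lambda}G^\pm(\rho)\,d\eta+O(R^{b-1}\log^nR),\tag{5}$$
where $\sigma_\lambda$ is the slice of $\sigma$ at height $\lambda$, and
$$G^\pm(\rho)=\frac{\det\varepsilon}{\operatorname{covol}\Lambda_U}\sum_{T\in\varepsilon\Lambda_A}\int\chi\cdot\big(1-\vartheta^2Q(X,X)\big)_+\,J_\pm\;d\omega\,dx\,dw .$$
The integral in (5) is finite, because it is a finite sum of integrals of bounded functions $\psi$ with bounded support.

The summand in $G^\pm$ is Lipschitz in $(T,\rho)$ and has bounded support in $T$. Thus $G^\pm$ is a Riemann sum whose mesh sizes are monomials in $\rho$. It extends continuously to $[0,1]^{n+1}$, a sum of mesh zero being read as an integral. If $\pi_i$ denotes the operation of setting $\rho_i=0$, then
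$$|G^\pm-\pi_iG^\pm|\ll\rho_i.\tag{6}$$

## 4. Proofs of Theorem 1 and Corollary 3

Put $G=G^++G^-$ and $\lambda_i=\lambda(\gamma_i)$. Call $\gamma_i$ *active* if $\pi_iG\not\equiv0$. Call it the *bulk* generator if $\eta(\gamma_i)=0$.

An active generator has $\lambda_i>0$. Otherwise, by continuity, $G$ would be bounded below on an infinite tube in some slice $\sigma_\lambda$, contradicting the finiteness of (5).

### 4.1. The polynomial

Expand
$$G^\pm=\sum_{I\subset\{0,\dots,n\}}G_I,\qquad G_I=\prod_{i\in I}(1-\pi_i)\prod_{i\notin I}\pi_i\;G^\pm .$$
The function $G_I$ depends only on the $r_i=-\log\rho_i$ with $i\in I$. By (6) it is $O(\exp(-\sum_Ir_i/(n+1)))$. It vanishes unless $\lambda_i>0$ for every $i\notin I$.

The slice is $\sum\lambda_ir_i=\lambda$. If $I$ contains all indices, the integral of $G_I$ over the slice is exponentially small in $\lambda$. If $I$ omits $k+1$ indices, that integral is a constant times
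$$\int_{\sum_I\lambda_ir_i\le\lambda}G_I\cdot\Big(\lambda-\sum_I\lambda_ir_i\Big)^k\,dr_I .$$
Extending this integral to all $r_I\ge0$ introduces an exponentially small error and gives a polynomial in $\lambda$ of degree at most $k$.

Summing over cones and sectors, we obtain polynomials $\tilde P^\pm$ of degree at most $m$ and a small $\delta'>0$ with
$$\int_0^L\mathcal N^\pm(u)\,du=L\,\mathcal M^\pm(L)=L^{b/2+1}\tilde P^\pm(\log L)+O(L^{b/2+1-\delta'}).$$
Since $\mathcal N^\pm$ is monotone, it lies between the backward and forward difference quotients of the left side with step $L^{1-\delta'/2}$. This gives the expansion in Theorem 1(b), with $\delta=\delta'/3$.

### 4.2. The contributions of the generators

For fixed $\eta$ and $R\to\infty$, no weight is frozen and $\varepsilon\to0$. The limit of $G^\pm$ is then the weighted Jacobian density of the map $(s,v)\mapsto v$ from $V^+$ to $V_{\mathbb R}$, divided by the covolume of $\Lambda$. In the Hodge metric, this Jacobian is $\Theta_s(v)$ and the covolume is $|\operatorname{disc}Q|^{1/2}$.

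So the bulk generators contribute exactly the prediction $c^\pm$, and the prediction holds over relatively compact definable open sets. Exhausting $S$ by such sets gives $\lim P^\pm\ge c^\pm$. This finishes Theorem 1(b).

We record three more consequences.

**(C1)** If $\sigma$ has no active generator, the integral in (5) tends to 0. If $\gamma_i$ is its only active generator, the integral tends to that of $\pi_iG^\pm$. Indeed, (6) gives $G\ll\min_{j\ne i}\rho_j$, so dominated convergence applies.

**(C2)** If a non-bulk generator is active, then $\lim P>c$. Indeed, $G$ is bounded below on a subset of $\sigma_\lambda$ of fixed volume, whose image in $S$ leaves every compact set.

**(C3)** If $G>0$ at a point where at least two of the $\rho_i$ vanish, then $\deg P\ge1$. Indeed, a neighbourhood of that point meets $\sigma_\lambda$ in volume $\gg\lambda$.

Formula (1) is the computation of [AD] and [DSZ], which we recall. By homogeneity, integrating $\Theta_s$ over the unit ball gives $\pi^{b/2}/\Gamma(b/2+1)$ times its integral against $e^{-\pi Q(v,v)}$. For a definite flat form, Wick's formula and the Gauss equation identify this Gaussian integral with the Euler form of $V^-$. Here $Q$ is negative on $V^-$, which reverses the sign of the curvature. We obtain $(-1)^mc_m(\bar E)=c_m(E)$.

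### 4.3. The columns $x_j$

Let $(\eta,\lambda)$ go to infinity in $\sigma$ along a half-line on which $R\to\infty$. Call a weight $l$ *large* if $a_l/R\to\infty$, and *critical* if $a_l/R$ is constant. The *rows of $l$* are the derivatives of $X'_{-l}-c_lX'_l$. Put $\tilde N_j=\nu^\circ N_j(\nu^\circ)^{-1}$.

**Lemma 6.** Suppose $y_j\to\infty$. In the limit, the $x_j$-column of $d\mathcal E$ vanishes outside the rows of large weights. Its entries in the rows of $l'$ come only from the blocks $V_{-l}\to V_{-l'}$ of $-\tilde N_j$ with $l$ critical. Such a block is zero unless $a_{l'}\ge y_ja_l$.

*Proof.* Some $\tau_k$ with $k\ge j$ tends to 0. By Proposition 4(4), $\partial_{x_j}\nu^\circ$ and $\partial_{x_j}c_l$ vanish in the limit. So (4) reduces to $\partial_{x_j}X'=-\hat e\tilde N_j\hat e^{-1}X'$.

By (F2) and the triangularity of $\nu^\circ$, every nonzero block of $\tilde N_j$ decreases $a$ by a factor of at least $y_j$. A block survives in the limit only if it decreases $\hat a$ by a bounded factor. The vector $X'$ is supported on weights with $R^{-1}\le a\le R$. So the source of a surviving block has $a\asymp R^{-1}$, and its target has $a=o(R^{-1})$. ∎

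*Proof of Theorem 1(c).* The hypothesis gives $|l_k|\le2$ for every weight, so $a_l\le y_1$. Along a non-bulk generator, $y_1\to\infty$. If that generator is active, then also $R\to\infty$, and Lemma 6 requires a weight with $a_{l'}\gg y_1R$. This is impossible. So only the bulk generator can be active, and (C1) applies. ∎

*Proof of Corollary 3.* The total degree of the $j$-dimensional components is the number of isolated points of $\mathrm{Hdg}(L)$ over a very general linear section of codimension $j$. Hodge classes are self-dual. By §3.1, $O(L^{b/2}\log^mL)$ lattice vectors occur in each sector of that section. By definability, each gives boundedly many isolated points. This proves the upper bound.

In weight two, vacua are the same as Hodge classes, and $N^3=0$ by the monodromy theorem. The section $v^-$ is a holomorphic section of $V/F^1$, so all components have codimension at most $r$.

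Over a linear section of dimension less than $r$, no vacuum is regular. Theorem 1(a) puts these contributions in the error term. Over $S'$ the variation is balanced and all signs are positive. Apply Theorem 1 and (1). ∎

## 5. Proof of Theorem 2

Work near the product of a large complex structure point and a cusp of $Y$, with $\chi=1$ near that point. Formula (5) is local, so no cover is needed here. Let $z_0=x_0+iy_0$ be the modular parameter, with $0\le x_0<\varpi$, where $\varpi$ is the width of the cusp.

Write $v=f\otimes e_-+g\otimes e_+$ with $f,g\in H$. Here $e_\pm$ is the standard integral basis of $H^1$, with Hodge norms $y_0^{\pm1/2}$ at $x_0=0$. We use the tensor product splitting. By uniqueness in Gram–Schmidt, $\nu$ is the tensor product of the corresponding maps for the two factors. Self-duality becomes
$$f'=\pm y_0\,(\nu_HC_H\nu_H^{-1})\,g',\qquad f'=\nu_H(f-x_0g),\quad g'=\nu_Hg,$$
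with a fixed sign.

### 5.1. Part (a)

Let $\xi$ generate $\mathrm{gr}_3$. The limit Hodge structures on $\mathrm{gr}^WH$ are of Tate type. By (2), the data of Proposition 4 for $H$ at $\tau_n=0$ are those of the split orbit $e^{iN_y}\,\mathrm{gr}F$. Its Weil operator $C_y$ is the Hodge–Lefschetz star operator of $N_y$. So there are nonzero constants $\alpha_i$, independent of $y$, with
$$C_y\xi=\alpha_0N_y^3\xi,\qquad C_yN_y^2\xi=\alpha_1N_y\xi,\qquad C_yN_yp=\alpha_2p$$
for all $p\in\mathrm{gr}_1$ with $N_y^2p=0$. By polarization, $Q(\xi,N_y^3\xi)$ and $Q(p,N_yp)$ have the same sign. Positivity of the Hodge norms of $N_y^2\xi$ and $N_yp$ then gives $\alpha_1\alpha_2<0$.

Consider the half-lines
$$y_j=R^2\bar y_j\quad(1\le j\le n),\qquad y_0=R^4\bar y_0.\tag{7}$$
Index components by their $W$-degree. Then $g_3,g_1$ are large and $t=(f_3,g_{-1})$ is critical. The other components have $\hat a\asymp R^{-1}$. Write
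$$(f_1,f_{-1},f_{-3})=R^2u,\qquad g_{-3}=R^2u' .$$
Up to an invertible linear change of equations, the limit of the system $\mathcal E=0$ is
$$u_1=\pm\bar y_0C_{\bar y}\,g_{-1},\qquad u'=\mp\bar y_0^{-1}C_{\bar y}f_3,\tag{8}$$
$$\big(\nu_H^\circ e^{-N_x}(u-x_0u')\big)_i=0\qquad(i=-1,-3).\tag{9}$$
Here $\nu_H^\circ$ preserves $W$ and is independent of $x$. Since (8) does not involve $(x,x_0)$, the Jacobian is block triangular. We show that both blocks are invertible when $f_3=\xi$ and $g_{-1}=N_{\bar y}^2\xi$.

*The block of (8).* Under scaling of $\bar y$ and of $\bar y_0$, the two right sides have bidegrees $(-1,1)$ and $(3,-1)$. These are independent, so the two scalings account for the directions $N_{\bar y}\xi\in\mathrm{gr}_1$ and $\mathrm{gr}_{-3}$.

Now vary $\bar y$ in a direction $\zeta$ for which $p=N_\zeta\xi$ satisfies $N_{\bar y}^2p=0$. Then $C_{\bar y}\xi$ is stationary. Differentiating $C_yN_y^2\xi=\alpha_1N_y\xi$ gives
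$$(\partial_\zeta C_{\bar y})\,g_{-1}=(\alpha_1-2\alpha_2)\,p .$$
The coefficient is nonzero, so the block is invertible.

*The block of (9).* The $x_0$-derivative is $-u'$, a nonzero element of $\mathrm{gr}_{-3}$. Modulo $W_{-3}$, the $x$-derivative is $\zeta\mapsto-N_\zeta u_1$, followed by an automorphism of $\mathrm{gr}_{-1}$. Since $u_1$ is a nonzero multiple of $N_{\bar y}\xi$, this is invertible: both $\zeta\mapsto N_\zeta\xi$ and $N_{\bar y}:\mathrm{gr}_1\to\mathrm{gr}_{-1}$ are isomorphisms.

Thus the limit of $J$ is a nonzero polynomial in $t$, so it is nonzero at some $t\in\Lambda_A$. Replace $(\bar y,\bar y_0)$ by $(\epsilon\bar y,\epsilon^2\bar y_0)$. This multiplies $u$ and $u'$ by $\epsilon$ and preserves nondegeneracy. For small $\epsilon$, the critical weights are free and $Q(v,v)/L<1$. So $G$ has a positive limit, and (C2) proves (a). ∎

### 5.2. Part (b)

The operator $N_1$ has Jordan blocks of sizes $4,1,1$. By (F2), the weights of $H$ in the sector $y_1\ge y_2$ are $\pm(3,3)$, $\pm(1,1)$ and $\pm(0,1)$. Number them from 1 to 6 in decreasing order. For $1<\beta<2$, consider the half-lines
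$$y_1=R^{2+\beta}\bar y_1,\qquad y_0=R^\beta\bar y_0,\qquad y_2=R^{2-\beta}\bar y_2 .$$
The last two rows of the table give the limit of $\log a/\log R$ for each component of $v$.

| $i$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| $a$ on $H$ | $y_1^{3/2}$ | $y_1^{1/2}$ | $y_2^{1/2}$ | $y_2^{-1/2}$ | $y_1^{-1/2}$ | $y_1^{-3/2}$ |
| $g_i$ | $3+2\beta$ | $1+\beta$ | $1$ | $\beta-1$ | $-1$ | $-3-\beta$ |
| $f_i$ | $3+\beta$ | $1$ | $1-\beta$ | $-1$ | $-1-\beta$ | $-3-2\beta$ |

Take $\bar y_1/\bar y_0$ and $\bar y_0\bar y_2$ small. Then $g_1,g_2,f_1$ are frozen and $f_2,g_3,g_4$ are free. Up to factors with nonzero constant limits, the six equations are
$$g'_5=\frac{y_1}{y_0}f'_2,\qquad f'_4=y_0y_2\,g'_3,\qquad f'_3=\frac{y_0}{y_2}g'_4,\qquad g'_6=f'_6=f'_5=0 .$$

Assume that the three free components of $X'$ are nonzero. Both variables $\tau_k$ of $H$ tend to 0, so the $\eta$-derivatives of $\nu$ and of the $c_l$ vanish in the limit. The monomials $y_1/y_0$, $y_0y_2$ and $y_0/y_2$ are multiplicatively independent. So the first three equations have invertible derivative in $\eta$. By Lemma 6, they have zero derivative in $(x_0,x_1,x_2)$.

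By the same lemma, the derivatives of the last three equations in a direction $(\zeta_0,\zeta)$ of the variables $(x_0,x)$ are, after rescaling,
$$-(\tilde N_\zeta g'_5)_6,\qquad-(\tilde N_\zeta f'_4)_6,\qquad-\zeta_0g'_5 .$$
The vectors $f'_4$ and $g'_5$ form a basis of $\mathrm{gr}_{-1}$. The map $\zeta\mapsto N_\zeta\in\operatorname{Hom}(\mathrm{gr}_{-1},\mathrm{gr}_{-3})$ is an isomorphism, by duality with $\zeta\mapsto N_\zeta\xi$. The same holds for $\tilde N_\zeta$, since $\nu_H^\circ$ preserves $W$ in the limit. So this block is also invertible, and $J\neq0$.

In the limit, $G$ is a sum over lattice values of $(f_2,g_3)$ and an integral over the normalized coordinate $g_4$. Take a term with $f_2g_3\ne0$. If $\bar y_1/\bar y_0$, $\bar y_0\bar y_2$ and the normalized $g_4$ are small, then $Q(v,v)/L<1$. Hence $G$ has a positive limit.

For all but finitely many $\beta$, the direction of the half-line is not a generator of the subdivision. Then at least two of the $\rho_i$ tend to 0, and (C3) gives $\mathcal N(L)\gg L^6\log L$. Over a compact set there are only $O(L^6)$ regular vacua, by (3).

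For the mirror of $\mathbb P(1,1,1,6,9)[18]$, the $N_j$ act as cup product with divisors $D_j$ satisfying
$$D_1^3=9,\qquad D_1^2D_2=3,\qquad D_1D_2^2=1,\qquad D_2^3=0$$
[CFKM]. The matrix $(D_1D_iD_j)$ has rank one. So $N_1$ has rank 3 and $N_1^3\ne0$. ∎

### 5.3. Part (c)

**The active generators.** A nilpotent element of $\mathfrak{sp}_4$ with $N^3=0$ has $N^2=0$. So away from the large complex structure points, the monodromy cones of $V$ satisfy $N^3=0$, and only the bulk generator can be active. Near a large complex structure point, consider an active non-bulk generator. Index components by $W$-degree again.

*Suppose $y_1$ is bounded.* Then all $a_l\ll y_0^{1/2}$, and the $x_0$-column vanishes by Lemma 6.

*Suppose $y_0$ is bounded.* This includes the charts in the interior of $Y$. The $x_1$-column forces $f_3$ and $g_3$ to be large. By (4) and the product form of $\nu$, the derivatives of $f'_{-3}$ and $g'_{-3}$ are both multiples of $dx_1$ in the limit. So $J=0$.

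*Therefore $y_0$ and $y_1$ both tend to infinity.* By (4), the rows of large weights involve only $dx_0$ and $dx_1$. By Lemma 6, these two columns are supported in those rows. So there are exactly two large weights.

The $x_0$-column requires some $f_i$ to be critical, with $i=1$ or $3$. If $i=1$, then $g_1,f_3,g_3$ are all large, which is too many. So $f_3$ is critical and the large components are $g_3,g_1$. The row of $g_1$ is the derivative of $f'_{-1}$. It vanishes unless $g_{-1}$ is critical.

We conclude that $y_1^3/y_0\asymp y_0/y_1\asymp R^2$, which is the direction (7). No cone contains both this direction and the bulk one, since the wall $y_0y_1=R^2$ separates them strictly. So (C1) applies, and the extra term is the volume swept out by the solutions of (8) and (9), summed over $t$.

**The extra term.** Use coordinates given by generators of $\mathrm{gr}^WH_{\mathbb Z}$. Then $\Lambda_A=\mathbb Z^2$ and $\Lambda_U$ has covolume 1. Terms with $f_3g_{-1}=0$ have $J=0$.

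For the other terms, (8) maps $(\bar y_1,\bar y_0)$ bijectively onto a quadrant of values $(f_1,g_{-3})$. On this quadrant, unimodularity gives
$$Q(v,v)=2\big(|f_3g_{-3}|+|f_1g_{-1}|\big).$$
By (9), as $(x_1,x_0)$ ranges over $[0,1)\times[0,\varpi)$, the pair $(f_{-1},f_{-3})$ sweeps out area $\kappa_p\varpi|f_1g_{-3}|$. The total is
$$4\kappa_p\varpi\sum_{j,k\ge1}\ \int_{\substack{\alpha,\beta>0\\ j\alpha+k\beta\le L/2}}\alpha\beta\,d\alpha\,d\beta
=4\kappa_p\varpi\Big(\frac{\pi^2}{6}\Big)^2\frac{(L/2)^4}{24}
=\frac{\kappa_p\varpi}{144}\cdot\frac{(\pi L)^4}{24}.$$
This is homogeneous of degree 4 in $L$, so inserting and removing the smoothing weight does not change it. The cusp widths add up to $\mu$.

**Its sign.** Translate by $x$ and rescale by $e$. By (F1), the period map converges locally uniformly to the orbit $\operatorname{Sym}^3\boxtimes\operatorname{Sym}^1$ near $z_1=z_0=i$. In that model, the equation $v^-=0$ is $\partial\phi=0$, where
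$$\phi=\log\frac{|\mathcal W|^2}{y_1^3y_0},\qquad\mathcal W=Q(v,\Omega),$$
and $\Omega$ is the standard generator of $F^4$. The limits of our vacua have only the components $f_3,g_{-3},f_1,g_{-1}$. Self-duality at $(i,i)$ then gives
$$\mathcal W=\alpha(z_1^3-z_0)+\beta(z_1^2+z_0z_1),\qquad\alpha,\beta\in\mathbb R\setminus\{0\}.$$
Put $\zeta=\beta+i\alpha$. At $(i,i)$ we have $\mathcal W=-2\zeta\neq 0$, $\phi_{1\bar1}=3/4$, $\phi_{0\bar0}=1/4$, $\phi_{1\bar0}=0$, and
$$\phi_{11}=\frac{\beta-3i\alpha}{2\zeta},\qquad\phi_{10}=\frac{\beta+3i\alpha}{4\zeta},\qquad\phi_{00}=0 .$$
Let $\mathsf M$ be the matrix $(\phi_{jk})$ in a frame orthonormal for $(\phi_{j\bar k})$. The sign of the vacuum is the sign of
$$\det(1-\mathsf M\bar{\mathsf M})=-\frac{64\,\alpha^2\beta^2}{9\,|\zeta|^4}<0 .$$
So the whole extra term belongs to $P^-$.

**The index.** Let $\mathcal L$ be the Hodge line bundle on $Y$, of degree $\mu/12$. Then $E=(H^{2,1}\boxtimes\mathcal L)\oplus(H^{3,0}\boxtimes\mathcal L^{-1})$, and [LD] gives
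$$\int_Sc_2(E)=\frac\mu{12}\big(\deg H^{3,0}-\deg H^{2,1}\big).$$
Together with (1), this proves the formula for the index.

For the mirror quintic take $M=\{\psi\in\mathbb C:\psi^5\ne1\}$. Its only large complex structure point is $\psi=\infty$. There $\kappa=5$ for the coordinate $\psi^{-5}$ [COGP, Mo], so $\kappa_\infty=25$ on $M$.

The local exponents of the Picard–Fuchs equation show that the logarithmic Higgs map $H^{2,1}\to H^{1,2}\otimes\Omega^1(\log)$ is an isomorphism. They also show that $H^{3,0}\to H^{2,1}\otimes\Omega^1(\log)$ has exactly five simple zeros, at the conifold points. Since $\deg\Omega^1(\log)=4$, we get $\deg H^{2,1}=2$ and $\deg H^{3,0}=1$. The bracket in Theorem 2(c) is therefore $-1-25/12=-37/12$, whereas (1) gives $-1$. ∎
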